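\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{tm}{Theorem}[section]
\newtheorem{lemma}[tm]{Lemma}
\newtheorem{prop}[tm]{Proposition}
\newtheorem{cor}[tm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\begin{document}

\begin{abstract}
We study random sampling of a bandlimited function on a cube when its
spectrum is not known. Can a single set of little more than $s$ points serve
every spectrum that has at most $s$ degrees of freedom on the cube? The model
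case is the class of sums of $s$ exponentials with arbitrary real frequencies
in a given band. No separation is assumed, and the earlier bounds known to us
are at least quadratic in $s$.

(a) The answer is negative for uniformly distributed points. It is negative
for all choices of points if the cube is replaced by a ball of dimension at
least three.

(b) The answer is positive on the cube, in every dimension, for points drawn
from an explicit density. On an interval with time-bandwidth product $R$, a
set of $\cO(s\log s\,\log(Rs))$ points from the arcsine law satisfies a
sampling inequality for all such spectra at once, and order $s\log(R/s)$
points are necessary. On an interval, a function can also be reconstructed
from noisy values in time nearly linear in $s$.
\end{abstract}

\title[Random Sampling with Unknown Spectrum]{Random Sampling of Bandlimited
Functions with Unknown Spectrum}
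\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $Q=[0,1]^d$ and $R\ge1$. We consider functions with spectrum in the band
$[-R/2,R/2]^d$, observed on $Q$. Write $e_\xi(x)=e^{2\pi i\xi\cdot x}$ and
$\|f\|_E^2=\int_E|f|^2$. For a class of such functions we look for points
$x_j\in Q$ and weights $w_j\ge0$ such that the \emph{sampling inequality}
\begin{equation}\label{eq:samp}
A\|f\|_Q^2\le\sum_{j=1}^r w_j|f(x_j)|^2\le B\|f\|_Q^2
\end{equation}
holds on the whole class.

Bass and Gr\"ochenig \cite{BG10} treated, up to a dilation, the bandlimited
functions whose energy is concentrated on $Q$. They showed that
$\cO(R^{2d})$ independent uniform points suffice, and later that
$\cO(R^d\log R)$ points do \cite{BG13}. Here $R^d$ is the number of degrees of
freedom of the full band. A function that occupies a small part of the band has
far fewer. Since random points are chosen without reference to the spectrum,
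one may hope that they exploit this saving \emph{without knowing which part of
the band is occupied}. The basic test is the class
$$
\cE_k=\Big\{\sum_{l=1}^k c_le_{\xi_l}: c_l\in\bC,\ \xi_l\in[-R/2,R/2]^d\Big\}.
$$

For integer frequencies the hope is justified by compressed sensing. Cand\`es
and Tao \cite{CT06} showed that $k$ times a power of $\log N$ random samples
suffice for $k$ frequencies out of $N$. Haviv and Regev \cite{HR} obtained
$\cO(k\log^2k\log N)$, and Burstein, Iosevich, and Krause \cite{BIK} recently
obtained $\cO(k\log k\log N)$. Tang, Bhaskar, Shah, and Recht \cite{TBSR}
treat real frequencies under a separation condition.

Without separation much less is known. For $d=1$, Chen, Kane, Price, and Song
\cite{CKPS} recover $f\in\cE_k$ from a number of noisy samples that is
polynomial in $k$ and $\log R$. Up to logarithms, $k^4$ samples suffice by
Chen and Price \cite{CP}, and with polynomial running time by Song, Sun,
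Weinstein, and Zhang \cite{SSWZ}. Avron, Kapralov, Musco, Musco, Velingker,
and Zandieh \cite{AKM} describe a general spectrum by a measure $\mu$ and its
degrees of freedom by a number $s(\mu)$. They show for $d=1$ that
$\cO(s\log^2s)$ random samples suffice for \emph{one known} $\mu$ with
$s(\mu)\le s$. A union bound over candidates for $\mu$, as in \cite{MM}, costs
a further factor $k$ when $k$ frequencies are unknown.

Three difficulties separate this problem from the integer case.

(a) Nearby exponentials cancel. The coefficients of $f\in\cE_k$ are not
controlled by $\|f\|_Q$, and the closure of $\cE_k$ contains all polynomials
in one variable of degree less than $k$.

(b) There is no concentration on $Q$. The function may be enormous just
outside $Q$, and its energy in $Q$ may sit in a thin boundary layer.

(c) The class depends on about $k$ parameters, and a single sample may exceed
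the mean energy by a factor $k$. A direct metric entropy argument multiplies
these two numbers.

We show that none of this costs more than logarithms. Our main result
(Theorem~\ref{main}) gives one random set, of size $s$ times logarithmic
factors, that satisfies a sampling inequality \emph{simultaneously for all}
$\mu$ with $s(\mu)\le s$, in every dimension. For $\cE_k$ and $d=1$ the size
is $\cO(k\log k\log(Rk))$. For $R\ge k$ this is the order that \cite{BIK}
gives for integer frequencies. We also prove a sharp pointwise inequality
(Theorem~\ref{point}), which explains why the arcsine law suits every
spectrum, and we give a reconstruction whose running time is nearly linear in
$s$ (Theorem~\ref{algo}).

The proof represents $f$ locally by an absolutely convergent Fourier integral
whose frequencies are not those of $f$. The representation comes from a filter
that reproduces $f$. Such filters were introduced for denoising by Juditsky and
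Nemirovski \cite{JN} and were developed for shift-invariant spaces in
\cite{HJNO,Ost}. We take from that work the idea of averaging a projection
along its diagonals, and the use of several scales near the boundary. The
probabilistic step adapts the entropic descent of \cite{BIK} and the level
sets of \cite{HR}. The new points are the passage from filters to uniform
sampling inequalities, and a sharp analysis of filters at an endpoint by
spectral factorization.

Section~2 contains the negative results. Section~3 states and discusses the
positive ones, which are proved in Sections~4 and~5. Unless stated otherwise,
$C$ and $c$ are positive constants that depend only on $d$.

\section{Negative Results}

We begin with two obstructions. Both hold for arbitrary points and weights.

\subsection{The number of samples}
The first is the packing bound familiar from compressed sensing.

\begin{prop}\label{count}
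Let $N=\lfloor R\rfloor^d>4k$. If \eqref{eq:samp} holds on $\cE_{2k}$, then
$$
r\ge\frac{k\log(N/4k)}{4\log(1+2\sqrt{B/A})}.
$$
\end{prop}

\begin{proof}
The band contains at least $N$ integer points. By \cite[Lemma~10.12]{FR} there
are at least $(N/4k)^{k/2}$ sets of $k$ of them, any two of which share fewer
than $k/2$ points. The corresponding sums $k^{-1/2}\sum e_\xi$ have norm $1$
in $L^2(Q)$ and mutual distances at least $1$. The map
$f\mapsto(\sqrt{w_j}f(x_j))_j$ sends them to a $\sqrt A$-separated set in the
ball of radius $\sqrt B$ in $\bC^r$. Such a set has at most
$(1+2\sqrt{B/A})^{2r}$ elements.
\end{proof}

\subsection{Uniform distribution and curved boundaries}
The second obstruction comes from the boundary.

\begin{prop}\label{caps}
Replace $Q$ by the unit ball of $\bR^d$, and suppose that \eqref{eq:samp}
holds on $\cE_k$. If $k$ is large in terms of $d$ and $B/A$, then every cap
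$\{x\cdot\theta>1-\eta\}$, with $|\theta|=1$ and $\eta=(C\log k/k)^2$,
contains a sampling point. Consequently:

(i) for $d=1$, uniformly distributed points succeed with probability at most
$Cr(\log k/k)^2$;

(ii) for $d\ge2$, every choice of points has $r\ge c(k/\log k)^{d-1}$.
\end{prop}

\begin{proof}
Since $(e^{2\pi i\epsilon t}-1)/(2\pi i\epsilon)\to t$ as $\epsilon\to0$, the
inequality extends to all functions $P(x\cdot\theta)$ with $\deg P<k$. The
choice $P=1$ gives $\sum w_j\le CB$. Now let
$P(t)=T_{k-1}((2t+\eta)/(2-\eta))$, where $T_{k-1}$ is the Chebyshev
polynomial. Then $|P|\le1$ on $[-1,1-\eta]$, and
$P\ge\frac12(1+\sqrt\eta)^{k-1}$ on $[1-\eta/2,1]$. If the cap is empty, we get
$$
cA\,\eta^{(d+1)/2}(1+\sqrt\eta)^{2k-2}\le CB,
$$
which is false for large $k$. This gives (i). For (ii), note that there are
$c\eta^{-(d-1)/2}$ disjoint caps.
\end{proof}

\section{A Positive Result: Sampling with Unknown Spectrum}

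By Proposition~\ref{caps}, the sampling density has to increase toward the
boundary, and the shape of the domain matters. On the cube these are the only
precautions needed. We describe spectra as in \cite{AKM}.

\begin{definition}
Let $\mu$ be a finite positive measure on $[-R/2,R/2]^d$. The space $\cH_\mu$
consists of the functions
$$
f(x)=\int a(\xi)e_\xi(x)\,d\mu(\xi),\qquad\text{with norm}\quad
\|f\|_\mu=\|a\|_{L^2(\mu)}<\infty .
$$
Let $T_\mu=\int\langle\,\cdot\,,e_\xi\rangle e_\xi\,d\mu(\xi)$, a positive
trace class operator on $L^2(Q)$. The \emph{effective dimension} of $\mu$ is
$$
s(\mu)=\tr\big(T_\mu(I+T_\mu)^{-1}\big).
$$
We write $\cN(f)^2=\|f\|_Q^2+\|f\|_\mu^2$.
\end{definition}

The $\cH_\mu$ are the reproducing kernel Hilbert spaces with a
translation-invariant bandlimited kernel. If $\mu$ is $\epsilon^{-1}$ times
Lebesgue measure on a set $S$, then $\epsilon T_\mu$ is the operator of time
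and frequency limiting, and $s(\mu)$ is a smoothed count of its eigenvalues
above $\epsilon$.

Fix $s\ge2$ and $0<\delta\le1/2$. For $d=1$ put
\begin{equation}\label{eq:p1}
p(x)=\frac1{\pi\sqrt{x(1-x)}},\qquad\kappa=s .
\end{equation}
For $d\ge2$ let $J=\lceil C_0\log(s/\delta)\rceil$, with $C_0=C_0(d)$
sufficiently large, and put
\begin{equation}\label{eq:pd}
p(x)=\prod_{i=1}^d\frac1{Zx_i(1-x_i)}\quad\text{on }[2^{-J},1-2^{-J}]^d,
\qquad\kappa=s\log^d\frac s\delta .
\end{equation}
Here $Z=2\log(2^J-1)$, so that $p$ is a probability density.

\begin{tm}\label{main}
Let $u\ge1$, and let $x_1,\dots,x_r$ be independent random points with density
$p$, where
\begin{equation}\label{eq:r}
r\ge C\delta^{-4}\kappa\Big(\log\frac s\delta\,\log\frac{Rs}\delta+u\Big).
\end{equation}
With probability at least $1-e^{-u}$, the inequality
\begin{equation}\label{eq:main}
\Big|\frac1r\sum_{j=1}^r\frac{|f(x_j)|^2}{p(x_j)}-\|f\|_Q^2\Big|
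\le\delta\big(\|f\|_Q^2+\|f\|_\mu^2\big)
\end{equation}
holds simultaneously for all $\mu$ with $s(\mu)\le s$ and all $f\in\cH_\mu$.
\end{tm}

\begin{cor}\label{cor}
On the event of Theorem~\ref{main}, put $w_j=1/(rp(x_j))$.

(i) If $k\le s$, then \eqref{eq:samp} holds on $\cE_k$ with $A=1-\delta$ and
$B=1+\delta$.

(ii) Let $0<\epsilon\le1/2$ and $Ck\log^d(1/\epsilon)\le s$. Then
$$
\Big|\sum_{j=1}^rw_j|f(x_j)|^2-\|f\|_Q^2\Big|
\le\delta\|f\|_Q^2+\epsilon\|f\|_{\bR^d}^2
$$
for every $f\in L^2(\bR^d)$ whose spectrum lies in the band and can be covered
by $k$ unit cubes.
\end{cor}

\begin{proof}
(i) Take $\mu=t\sum_l\delta_{\xi_l}$. Then $T_\mu$ has rank at most $k$, so
$s(\mu)\le k$. Moreover $\|f\|_\mu^2=t^{-1}\sum|c_l|^2\to0$ as $t\to\infty$.

(ii) Let $\mu$ be $\epsilon^{-1}$ times Lebesgue measure on the spectrum. Then
$\|f\|_\mu^2=\epsilon\|f\|_{\bR^d}^2$, and $\mu$ has mass at most
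$k/\epsilon$. For any subspace $V\subseteq L^2(Q)$, splitting the trace along
$V\oplus V^\perp$ gives
$$
s(\mu)\le\dim V+\int\dist(e_\xi,V)^2\,d\mu(\xi).
$$
Let $\xi_l$ be the centers of the cubes, and let $V$ be spanned by the
functions $x^\alpha e_{\xi_l}$ with $|\alpha|<n$. By Taylor's formula the
distance is at most $(\pi d)^n/n!$. The choice $n=\lceil C\log(1/\epsilon)\rceil$
gives $s(\mu)\le kn^d+k$.
\end{proof}

The proof also yields the following deterministic inequality.

\begin{tm}\label{point}
Let $d=1$ and $s(\mu)\le s$. Then for all $f\in\cH_\mu$ and $x\in[0,1]$,
$$
|f(x)|^2\le C\min\Big(\frac s{\sqrt{x(1-x)}},\,s^2\Big)\,\cN(f)^2 .
$$
\end{tm}

For $f\in\cE_k$ we may take $s=k$ and replace $\cN(f)$ by $\|f\|_Q$. The bound
is then attained up to a constant at every $x$, as the Christoffel function of
the Legendre polynomials shows. The earlier interior bounds have
$1/(x(1-x))$ in place of its square root \cite{BE,AKM,EMM}. The endpoint bound
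$k^2$ for $\cE_k$ is due to K\'os \cite{Kos}.

Our last result concerns reconstruction.

\begin{tm}\label{algo}
Let $d=1$. There is a randomized algorithm with input $R$, $s\ge2$, and
$0<\epsilon\le1/2$ that has the following property. Let $s(\mu)\le s$, let
$f\in\cH_\mu$, and let $g\in L^2(Q)$ be arbitrary noise. The algorithm uses at
most $s\log^C(Rs/\epsilon)$ values of $f+g$ and as many arithmetic operations.
It returns a description of a function $f^\#$ such that, with probability at
least $9/10$,
$$
\|f^\#-f\|_Q\le C\big(\|g\|_Q+\|f\|_\mu+\epsilon\|f\|_Q\big).
$$
A value of $f^\#$ can be computed with $s\log^C(Rs/\epsilon)$ operations. For
$f\in\cE_k$ with $k\le s$, the term $\|f\|_\mu$ may be omitted.
\end{tm}

\subsection{Discussion and Open Problems}

1. Let $\delta$ be fixed and $R\ge s^2$. By Proposition~\ref{count}, the size
\eqref{eq:r} is optimal up to a factor $\log s$ for $d=1$, and up to a factor
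$\log^{d+1}s$ for $d\ge2$. We have not closed these gaps, and we have not
optimized the power of $\delta$.

2. Corollary~\ref{cor}(ii) asks for neither concentration on $Q$ nor knowledge
of the spectrum. It gives \eqref{eq:samp} as soon as $Q$ carries a fraction
$4\epsilon$ of the energy of $f$, at a cost logarithmic in $1/\epsilon$. For
concentrated functions that fill the whole band, the bound of \cite{BG13} is
smaller by logarithmic factors.

3. We do not know whether the product of arcsine laws allows $\kappa=s$ for
$d\ge2$. Our endpoint argument uses a factorization that is special to one
variable. We also do not know whether the exponent in
Proposition~\ref{caps}(ii) is sharp.

4. Take $s=2k$ and $\delta=1/2$. If $f^\#\in\cE_k$ fits the data $f(x_j)+g_j$
at least as well as $f\in\cE_k$ does in the weighted norm, then
$\|f^\#-f\|_Q^2\le8\sum w_j|g_j|^2$. This holds for all $f$ at once, but the
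fitting problem is not convex. Theorem~\ref{algo} is fast, but it concerns a
fixed pair $f,g$ and uses its own random points. Its output is given by a
different trigonometric polynomial on each of a few intervals, whereas the
algorithms of \cite{CKPS,SSWZ} return one expression on all of $Q$.

\section{Proof of Theorems~\ref{main} and~\ref{point}}

From now on $s(\mu)\le s$ and $f\in\cH_\mu$. We may assume that $\mu$ has
finite support. Indeed, after replacing $\mu$ by $\theta\mu$ with
$\theta\uparrow1$, we may suppose $s(\mu)<s$. Cut the band into small cubes,
and move the masses of $\mu$ and of $a\,d\mu$ in each cube to its center. This
gives $\mu^\circ$ and $f^\circ$ with $\|f^\circ\|_{\mu^\circ}\le\|f\|_\mu$. As
the mesh tends to zero, $f^\circ\to f$ uniformly on $Q$, and
$T_{\mu^\circ}\to T_\mu$ in trace norm, so that $s(\mu^\circ)\to s(\mu)$. In
Theorem~\ref{algo} the difference $f-f^\circ$ is added to the noise.

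\subsection{Reproducing Filters}

For $E\subseteq\bR^d$, let $\|f\|_{A(E)}$ be the infimum of the total
variations of the measures $\sigma$ such that $f=\int e_\xi\,d\sigma(\xi)$ on
$E$. It dominates $\sup_E|f|$. For $\varphi\in L^2(\bR^d)$ with compact
support, put
$$
\varphi\star f(x)=\int\varphi(t)f(x+t)\,dt,\qquad
\Phi(\xi)=\int\varphi(t)e^{2\pi i\xi\cdot t}\,dt .
$$
We call $\Phi$ the \emph{symbol} of $\varphi$. On $E$, the function
$\varphi\star f$ is the inverse Fourier transform of $\Phi$ times the Fourier
transform of $f\one_{E+\supp\varphi}$. Also
$f-\varphi\star f=\int(1-\Phi)ae_\xi\,d\mu$. The Cauchy--Schwarz inequality
therefore gives
\begin{align}
\|\varphi\star f\|_{A(E)}&\le\|\varphi\|_2\,\|f\|_{E+\supp\varphi},\label{eq:A1}\\
\|f-\varphi\star f\|_{A(\bR^d)}&\le\|1-\Phi\|_{L^2(\mu)}\|f\|_\mu.\label{eq:A2}
\end{align}

\begin{lemma}\label{filter}
(i) Let $B$ be a box whose sides are reciprocals of integers. There is a
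$\varphi\in L^2$ supported in $B-B$ whose symbol $\omega$ satisfies
$$
0\le\omega\le1,\qquad\int\omega\,d\xi\le\frac s{|B|},\qquad
\int(1-\omega)\,d\mu\le s .
$$
(ii) Each one-dimensional marginal $\mu_i$ of $\mu$ satisfies $s(\mu_i)\le s$.
\end{lemma}

\begin{proof}
Let $h(t)=t/(1+t)$. Give $B$ the normalized Lebesgue measure. Let
$\rho:\cH_\mu\to L^2(B)$ be the restriction, and put $G_B=\rho^*\rho$ and
$T_B=\rho\rho^*=\int\langle\,\cdot\,,e_\xi\rangle e_\xi\,d\mu$. Then
$s_B:=\tr h(T_B)=\tr h(G_B)$, and $s_Q=s(\mu)$.

Translations act unitarily on $\cH_\mu$, and translates of $B$ tile $Q$. Hence
$G_Q$ is an average of unitary conjugates of $G_B$. The function
$G\mapsto\tr h(G)$ is concave on positive matrices, so $s_B\le s_Q\le s$. The
same argument, with an edge of $Q$ in place of $B$, proves (ii).

Now define $\omega(\xi)=\langle h(T_B)e_\xi,e_\xi\rangle$, which lies in
$[0,1]$. If $\lambda_n$ and $v_n$ are the eigenvalues and normalized
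eigenfunctions of $T_B$, then
$$
\omega(\xi)=\sum_nh(\lambda_n)\,|B|^{-2}\,|\widehat{\one_Bv_n}(\xi)|^2 .
$$
So $\omega$ is the symbol of a function supported in $B-B$, and
$\int\omega\,d\xi=s_B/|B|$ by Plancherel's theorem. Finally,
$$
\int(1-\omega)\,d\mu=\int\langle(I+T_B)^{-1}e_\xi,e_\xi\rangle\,d\mu
=\tr\big((I+T_B)^{-1}T_B\big)=s_B.\qedhere
$$
\end{proof}

Let $B$ be as in the lemma, and let $2B$ be the concentric box with doubled
sides. Apply the lemma to a box with half the sides of $B$. Since
$\omega^2\le\omega$ and $(1-\omega)^2\le1-\omega$, the bounds \eqref{eq:A1} and
\eqref{eq:A2} give
\begin{equation}\label{eq:bulk}
|B|\,\|f\|_{A(B)}^2\le Cs\big(\|f\|_{2B}^2+|B|\,\|f\|_\mu^2\big).
\end{equation}
This estimate does not involve the coefficients of $f$, and so it removes
difficulty (a).

\subsection{Filters at an Endpoint}

In this subsection $d=1$. Near the endpoint $0$ we need a filter that looks
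mainly to the right. Let $\omega$ be given by Lemma~\ref{filter} for an
interval of length $1/2$. Then $\omega$ is entire of exponential type at most
$\pi$, and $\int\omega\le2s$. We use standard facts about Hardy spaces of the
upper half-plane \cite[Ch.~II]{Gar}.

\begin{lemma}\label{outer}
There is a function $b\in L^2$ supported in $[0,1/2]$ such that
$F(\xi)=1-\int b(t)e^{2\pi i\xi t}\,dt$ satisfies $|F|^2=1-\omega$ on $\bR$, and
\begin{equation}\label{eq:tail}
\int|b|^2\le Cs^2,\qquad
\int\min\Big(1,\frac t\tau\Big)|b(t)|^2\,dt\le\frac{Cs}{\sqrt\tau}
\quad(0<\tau\le1).
\end{equation}
\end{lemma}

\begin{proof}
Put $\psi=1-\omega$ and $v=-\log\psi\ge0$. Let $P_y$ be the Poisson kernel.

\textit{Step 1: The size of $v$.} By Bernstein's inequality, $|\omega'|\le\pi$.
Call $[l,l+1]$, $l\in\bZ$, bad if it contains a point where $\omega>1/2$. A bad
interval contributes at least $c$ to $\int\omega$, so there are at most $Cs$ of
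them. Let $\Gamma_n$ be the components of their union, and let
$L_n=|\Gamma_n|\ge1$. Then $\sum L_n\le Cs$, and $v\le2\omega$ outside the
$\Gamma_n$. At the endpoints of $\Gamma_n$ we have $\psi\ge1/2$.

The function $e^{\pi iz}\psi(z)$ is bounded in the upper half-plane, and $\psi$
is real on $\bR$. Therefore
\begin{equation}\label{eq:poisson}
\log|\psi(\xi+iy)|\le\pi|y|-(P_{|y|}*v)(\xi),\qquad y\ne0 .
\end{equation}
Average this over the circle of radius $L_n$ about an endpoint of $\Gamma_n$.
For $t\in\Gamma_n$, the average of $P_{|y|}(\xi-t)$ is at least
$1/(2\pi^2L_n)$. Since $\log|\psi|$ is subharmonic, we obtain
$-\log2\le\pi L_n-(2\pi^2L_n)^{-1}\int_{\Gamma_n}v$. Thus
\begin{equation}\label{eq:mass}
\int_{\Gamma_n}v\le CL_n^2,\qquad\int_\bR v\le Cs^2 .
\end{equation}
Also $v\in L^2$, since it has only finitely many singularities, all
logarithmic.

\textit{Step 2: Factorization.} This step is the classical construction of
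Fej\'er, Riesz, and Akhiezer. For $z=\xi+iy$ with $y>0$, let
$$
F(z)=\exp\Big(-\frac1{2\pi i}\int\frac{v(t)}{t-z}\,dt\Big),
\qquad\text{so that}\qquad|F(z)|^2=e^{-(P_y*v)(\xi)}\le1 .
$$
The exponent belongs to $H^2$ and has nonpositive real part, so $1-F\in H^2$.
Hence $1-F(z)=\int_0^\infty b(t)e^{2\pi izt}\,dt$ with $b\in L^2$, and
$|F|^2=\psi$ almost everywhere on $\bR$.

By \eqref{eq:poisson}, $e^{\pi iz}\psi(z)/F(z)$ is bounded in the upper
half-plane. Its boundary values are $e^{\pi i\xi}\overline{F(\xi)}$. So
$e^{\pi i\xi}(1-\overline{F(\xi)})$ is the boundary function of a bounded
analytic function. It lies in $L^2$, and hence in $H^2$. This means that $b=0$
on $(1/2,\infty)$. In particular $F$ is entire, and $|F|^2=\psi$ everywhere on
$\bR$.

\textit{Step 3: The tail of $b$.} We use the identity
$$
|1-F|^2=2\re(1-F)-(1-|F|^2).
$$
It shows that $\re(1-F)$ is integrable on $\bR$. Since $\re(1-F)$ is the
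Poisson integral of its boundary values, it has the same integral over every
horizontal line. By Plancherel's theorem,
\begin{align*}
\int(1-e^{-4\pi yt})|b(t)|^2\,dt
&=\int\big(1-|F(\xi+iy)|^2\big)\,d\xi-\int\omega\,d\xi\\
&\le\int\min(1,P_y*v)\,d\xi .
\end{align*}
The right side is at most $\int v\le Cs^2$. Letting $y\to\infty$ gives the
first bound in \eqref{eq:tail}.

For the second bound, use $v\le2\omega+\sum_nv\one_{\Gamma_n}$ and the
subadditivity of $\min(1,\cdot)$. By \eqref{eq:mass}, the right side is at most
$$
2\int\omega+\sum_n\int\min\Big(1,\frac{CL_n^2\,y}{\dist(\xi,\Gamma_n)^2}\Big)d\xi
\le4s+C\sum_nL_n(1+\sqrt y)\le Cs(1+\sqrt y).
$$
Now take $y=1/\tau$.
\end{proof}

For $J\ge2$, let $\cI_J$ consist of the intervals $I_j=[2^{-j-1},2^{-j}]$,
$1\le j<J$, and their images under $x\mapsto1-x$. They fill
$[2^{-J},1-2^{-J}]$. The intervals $2I$, $I\in\cI_J$, lie in $[0,1]$ and have
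bounded overlap. Let $\cI_J^+$ be $\cI_J$ together with the end interval
$I_J=[0,2^{-J}]$ and its mirror image.

\begin{prop}\label{edge}
Let $d=1$ and $J=\lceil2\log_2s\rceil$. Then
$$
\sum_{I\in\cI_J^+}|I|^{1/2}\,\|f\|_{A(I)}^2\le Cs\,\cN(f)^2 .
$$
\end{prop}

\begin{proof}
By reflection it suffices to treat $I_1,\dots,I_J$. For each $j$ we construct a
filter $\varphi_j$, with symbol $\Phi_j$, such that
\begin{equation}\label{eq:three}
|1-\Phi_j|\le|F|,\qquad\|\varphi_j\|_2^2\le Cs2^{j/2},\qquad
\int_\tau^\infty|\varphi_j|^2\le\frac{Cs}{\sqrt\tau}\quad(0<\tau\le1).
\end{equation}
For $j=J$ take $\varphi_J=b$. It is supported in $[0,1/2]$, and
\eqref{eq:three} follows from Lemma~\ref{outer} because $2^{J/2}\ge s$.

For $j<J$ put $\eta=2^{-j-2}$ and
$$
F_\eta(\xi)=1-\int_0^\eta(1-t/\eta)\,b(t)e^{2\pi i\xi t}\,dt,\qquad
\Phi_j=1-F\overline{F_\eta}.
$$
Since $F_\eta$ is the convolution of $F$ with a Fej\'er kernel, $|F_\eta|\le1$.
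This gives the first bound in \eqref{eq:three}. Next,
$\Phi_j=\omega+F\,(\overline F-\overline{F_\eta})$, so by \eqref{eq:tail}
$$
\|\Phi_j\|_2\le\|\omega\|_2+\|\min(1,t/\eta)\,b\|_2\le C\sqrt s\,\eta^{-1/4}.
$$
Finally, $\Phi_j=(1-\overline{F_\eta})+(1-F)\overline{F_\eta}$, and
$\overline{F_\eta}$ is the symbol of a measure $m$ supported in $[-\eta,0]$.
Hence $\varphi_j$ is supported in $[-\eta,1/2]$, and on $[\tau,\infty)$ it
coincides with $(b\one_{[\tau,\infty)})*m$. Convolution with $m$ is a
contraction of $L^2$, so the third bound follows from \eqref{eq:tail}.

Let $I_i^*=[2^{-i-2},2^{-i+1}]$ for $1\le i<J$, and $I_J^*=[0,2^{-J+1}]$.
These intervals lie in $[0,1]$ and have bounded overlap. Split $\varphi_j$ into
its part on $t\le2^{-j}$ and its parts on $[2^{-i-1},2^{-i}]$, $1\le i<j$. For
$x\in I_j$, these parts read $f$ only on $I_j^*$ and on $I_i^*$, respectively.
Apply \eqref{eq:A1} to each part. Then apply \eqref{eq:A2}, using
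$\int|F|^2\,d\mu\le s$. We obtain
$$
2^{-j/4}\|f\|_{A(I_j)}\le C\sqrt s\sum_{i=1}^j2^{-(j-i)/4}\|f\|_{I_i^*}
+2^{-j/4}\sqrt s\,\|f\|_\mu .
$$
Square, sum over $j$, and use Young's inequality for sequences.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{point}]
For $x\in I\in\cI_J^+$, Proposition~\ref{edge} gives
$|f(x)|^2\le Cs|I|^{-1/2}\cN(f)^2$. Moreover
$|I|\ge c\max(x(1-x),s^{-2})$.
\end{proof}

\subsection{Preparation for the proof of Theorem~\ref{main}}

We return to arbitrary $d$. We need crude bounds for the boundary layer and
for the gradient. Only now does the width of the band enter.

\begin{lemma}\label{crude}
For $0<\eta<1/2$,
$$
\|f\|_{Q\setminus[\eta,1-\eta]^d}^2\le Cs^2\eta\,\cN(f)^2,\qquad
\sup_Q|\nabla f|\le Cs^d(R+s^2)\,\cN(f).
$$
\end{lemma}

\begin{proof}
The restriction of $f$ to a line parallel to the $i$-th axis belongs to
$\cH_{\mu_i}$, with norm at most $\|f\|_\mu$. By Lemma~\ref{filter}(ii) and
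Theorem~\ref{point},
$$
\sup_{0\le x_i\le1}|f(x)|^2\le Cs^2\Big(\int_0^1|f(x)|^2\,dx_i+\|f\|_\mu^2\Big).
$$
Integration over the other variables gives the first claim. Applying this bound
in each variable in turn gives $\sup_Q|f|\le Cs^d\cN(f)$. Since
$\partial_if\in\cH_\mu$, it remains to prove that
\begin{equation}\label{eq:markov}
\cN(\partial_if)\le C(R+s^2)\,\cN(f).
\end{equation}

First let $d=1$. Consider $D=-i\,d/dx$ on the finite-dimensional space
$\cH_\mu$, with the Hilbert norm $\cN$. Its eigenvalues are real and at most
$\pi R$ in modulus. It is symmetric for the inner product of $\|\cdot\|_\mu$,
so integration by parts gives
$$
\langle(D-D^*)f_1,f_2\rangle
=-i\big(f_1(1)\overline{f_2(1)}-f_1(0)\overline{f_2(0)}\big).
$$
By Theorem~\ref{point}, the Hilbert--Schmidt norm of $D-D^*$ is at most $Cs^2$.
In a suitable orthonormal basis, $D$ is a real diagonal matrix plus a strictly
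upper triangular matrix $U$. Hence
$$
\|D\|\le\pi R+\|U\|_{HS}\le\pi R+\|D-D^*\|_{HS}\le\pi R+Cs^2 .
$$
For $d\ge2$, apply this on each line and integrate over the other variables.
Together with $\|\partial_if\|_\mu\le\pi R\|f\|_\mu$, this gives
\eqref{eq:markov}.
\end{proof}

\subsection{Proof of the sampling inequality}

The probabilistic input is the following deviation inequality. It is a form of
the estimates in \cite{HR,BIK} for an arbitrary bounded family of functions,
and we claim no novelty for it. We include a proof because our family is not
orthogonal.

\begin{tm}\label{dev}
Let $\psi_1,\dots,\psi_N$, $N\ge2$, be measurable functions on a probability
space $(X,\nu)$ with $|\psi_a|\le1$. Let $x_1,\dots,x_r$ be independent with
law $\nu$, and let $0<\delta\le1/2$ and $u\ge1$. With probability at least
$1-e^{-u}$, every $G=\sum c_a\psi_a$ satisfies
$$
\Big|\frac1r\sum_{j=1}^r|G(x_j)|^2-\int|G|^2d\nu\Big|
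\le\delta\int|G|^2d\nu+\frac{C\Lambda}{\delta^3r}\Big(\sum_a|c_a|\Big)^2,
$$
where $\Lambda=\log N\,\log(2+r/\log N)+u$ and $C$ is absolute.
\end{tm}

We first deduce the main theorem from it.

\begin{proof}[Proof of Theorem~\ref{main}]
Normalize $\cN(f)=1$ and put $w=1/p$. For $d=1$, partition $Q'=Q$ into the
intervals $B$ of Proposition~\ref{edge}. For $d\ge2$, partition
$Q'=[2^{-J},1-2^{-J}]^d$ into the products $B$ of intervals from $\cI_J$. In
this case $\|f\|^2_{Q\setminus Q'}\le\delta/2$ by Lemma~\ref{crude}, provided
$C_0$ is large. We take all boxes to be half-open.

Let $w_B=\sup_Bw$. Then $w_B\le C|B|^{1/2}$ for $d=1$, and $w_B\le(2Z)^d|B|$
for $d\ge2$. By Proposition~\ref{edge} in the first case, and by
\eqref{eq:bulk} and bounded overlap in the second,
\begin{equation}\label{eq:sum}
\sum_Bw_B\|f\|_{A(B)}^2\le C\kappa .
\end{equation}

We now pass to a finite family that does not depend on $\mu$. Let $n\ge2^J$ be
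a power of two, and let $[x]=\lfloor nx\rfloor/n$, taken coordinatewise. Then
$[x]$ lies in the same box as $x$. On $B$ write $f=\int e_\xi\,d\sigma_B$ with
$\|\sigma_B\|\le2\|f\|_{A(B)}$. The value $e_\xi([x])$ depends only on $\xi$
modulo $n\bZ^d$. It changes by at most $C/n$ when $\xi$ is rounded to
$n^{-1}\bZ^d$. Consider therefore the functions
$$
\psi_{B,\xi}(x)=\one_B(x)\sqrt{w(x)/w_B}\;e_\xi([x]),\qquad
\xi\in n^{-1}\bZ^d\cap[0,n)^d,
$$
which are bounded by $1$. For each $B$ there is a combination $G_B$ of the
$\psi_{B,\xi}$, with coefficients of absolute sum at most
$2\sqrt{w_B}\|f\|_{A(B)}$, such that on $B$
$$
|\sqrt w\,f-G_B|\le\frac Cn\sqrt{w_B}\,\Big(\sup_Q|\nabla f|+\|f\|_{A(B)}\Big).
$$

Let $\delta'=c\delta$ with $c$ small. By Lemma~\ref{crude} and \eqref{eq:sum},
the right side is at most $\delta'$ for some $n\le(Rs/\delta)^C$ that does not
depend on $f$ or $\mu$. The total number $N$ of the functions $\psi_{B,\xi}$
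then satisfies $\log N\le C\log(Rs/\delta)$.

Apply Theorem~\ref{dev} to this family, with $d\nu=p\,dx$ and with $\delta'$
in place of $\delta$. The resulting event does not depend on $f$ or $\mu$. On
this event, add the inequalities for the functions $G_B$, whose supports are
disjoint. With $G=\sum_BG_B$, we get from \eqref{eq:sum}
$$
\Big|\frac1r\sum_j|G(x_j)|^2-\int|G|^2d\nu\Big|
\le\delta'\int|G|^2d\nu+\frac{C\kappa\Lambda}{\delta'^3r}.
$$
By \eqref{eq:r}, the last term is at most $\delta'$. Finally,
$|G-\sqrt wf|\le\delta'$ on $Q'$, and
$\int|\sqrt wf|^2d\nu=\|f\|_{Q'}^2\le1$. Hence
$$
\Big|\frac1r\sum_jw(x_j)|f(x_j)|^2-\|f\|_{Q'}^2\Big|\le C\delta'\le\delta/2 ,
$$
and \eqref{eq:main} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dev}]
We may assume $r\ge\log N$, since otherwise the claim is trivial. It suffices
to prove it for small $\delta$, with $C\delta$ in place of $\delta$ in the
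first term.

\textit{Step 1: A finite population.} Let $M=\lceil r^2/\log N\rceil\ge r$.
Draw $y_1,\dots,y_M$ independently from $\nu$, and obtain $x_1,\dots,x_r$ by
sampling from them without replacement. Let $\nu_M$ and $\nu_r$ be the two
empirical measures. Apply Hoeffding's inequality to the $N^2$ products
$\psi_a\overline{\psi_{a'}}$. With probability at least $1-e^{-u}/2$, every $G$
satisfies
$$
\Big|\int|G|^2d(\nu_M-\nu)\Big|
\le C\sqrt{\frac{\log N+u}M}\Big(\sum|c_a|\Big)^2
\le\frac{C\Lambda}r\Big(\sum|c_a|\Big)^2 .
$$
We fix $y_1,\dots,y_M$ and compare $\nu_r$ with $\nu_M$. By homogeneity we may
assume that $G=\sum_\chi q_\chi\chi$, where $q$ is a probability vector and
$\chi$ runs over the $4N$ functions $\pm\psi_a,\pm i\psi_a$.

\textit{Step 2: Entropic descent.} For a probability vector $\pi$, write
$G_\pi=\sum\pi_\chi\chi$. Start with the uniform $\pi$, and proceed in stages
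$l=1,2,\dots$, with $\gamma_l=\delta2^{-l-1}$. In stage $l$, as long as there
are $m\le M$ and $\zeta\in\{\pm1,\pm i\}$ with
$$
\re\big(\zeta(G-G_\pi)(y_m)\big)>\gamma_l,
$$
multiply each $\pi_\chi$ by $\exp(\gamma_l\re(\zeta\chi(y_m)))$ and
renormalize. By Hoeffding's lemma, the logarithm of the normalizing constant is
at most $\gamma_l\re(\zeta G_\pi(y_m))+\gamma_l^2/2$. So each update lowers
$\sum q_\chi\log(q_\chi/\pi_\chi)$ by at least $\gamma_l^2/2$. This quantity is
nonnegative, and initially it is at most $\log(4N)$. If stage $l$ has $n_l$
updates, it follows that
\begin{equation}\label{eq:budget}
\sum_l4^{-l}n_l\le C\delta^{-2}\log N .
\end{equation}
At the end of stage $l$ we have a function $G_l$ with $|G-G_l|\le\delta2^{-l}$
at all the points $y_m$.

\textit{Step 3: Counting.} The function $G_l$ is determined by a
\emph{record}: the number $l$ and, for each stage up to $l$, the multiplicities
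of the $4M$ pairs $(m,\zeta)$. Let $t=\log N/(2M)\le1/2$. Give a record the
weight
$$
e^{-H_l}=2^{-l}\prod_{l'\le l}(1-t)^{4M}t^{n_{l'}} .
$$
The weights of all possible records sum to $1$. We have
$H_l\le Cl\log N+\log(1/t)\sum_{l'\le l}n_{l'}$, and so by \eqref{eq:budget}
\begin{equation}\label{eq:H}
\sum_l4^{-l}(H_l+u+2)\le C\delta^{-2}\Lambda .
\end{equation}

\textit{Step 4: Levels.} Let
$\Theta_l(z)=\min(|z|,2^{1-l})^2-\min(|z|,2^{-l})^2$. Then
$0\le\Theta_l\le3\cdot4^{-l}$, and $\sum_{l\ge1}\Theta_l(z)=|z|^2$ for
$|z|\le1$. Bernstein's inequality remains valid for sampling without
replacement \cite[Thm.~4]{Hoe}. Apply it to each record, with failure
probability $2e^{-H_l-u-2}$. With probability at least $1-e^{-u}/2$, all
records satisfy
$$
\Big|\int\Theta_l(G_l)\,d(\nu_r-\nu_M)\Big|
\le\delta\int\Theta_l(G_l)\,d\nu_M+\frac{C4^{-l}(H_l+u+2)}{\delta r}.
$$
The function $\Theta_l$ has Lipschitz constant $4\cdot2^{-l}$ and vanishes for
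$|z|\le2^{-l}$. So at the points $y_m$,
$$
\Big|\sum_l\Theta_l(G_l)-|G|^2\Big|
\le\sum_l4\delta\,4^{-l}\,\one_{\{|G|\ge2^{-l-1}\}}\le22\,\delta|G|^2 .
$$
Sum the preceding inequality over $l$ and use \eqref{eq:H}. For $\delta\le1/44$
we obtain
$$
\Big|\int|G|^2d(\nu_r-\nu_M)\Big|\le C\delta\int|G|^2d\nu_M+\frac{C\Lambda}{\delta^3r}.
$$
Together with Step~1, this proves the theorem.
\end{proof}

\section{Proof of Theorem~\ref{algo}}

Here $d=1$. Powers of the filter of Lemma~\ref{filter} show that $f$ is locally
close to a sparse trigonometric polynomial with \emph{integer} frequencies. A
sparse Fourier transform then finds a good approximation.

Let $n=\lceil\log_2(1/\epsilon)\rceil$ and $J=\lceil2\log_2(s/\epsilon)\rceil$.
For $I\in\cI_J$, let $I'$ be the concentric interval of length $\frac32|I|$.
In the coordinate in which $I'=[-\frac12,\frac12]$, we have
$I=[-\frac13,\frac13]$ and $2I=[-\frac23,\frac23]$. In this coordinate define
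$$
W=\one_{[-5/12,5/12]}*\beta^{*n},\qquad\beta=6n\,\one_{[-1/(12n),1/(12n)]}.
$$
This is an explicit spline, with $0\le W\le1$, $W=1$ on $I$, and
$\supp W\subseteq I'$. Moreover $|\widehat W|\le1$, and
\begin{equation}\label{eq:W}
|\widehat W(\xi)|\le\frac1{\pi|\xi|}\Big(\frac{6n}{\pi|\xi|}\Big)^n
\le2^{-n}\frac{2n}{\xi^2}\qquad\text{for }|\xi|\ge4n .
\end{equation}

\begin{lemma}\label{sparse}
There is a trigonometric polynomial $P$ of period $|I'|$, with at most
$K=\lceil Csn^3\rceil$ terms, such that
$$
\|Wf-P\|_{I'}^2\le C\epsilon^2\|f\|_{2I}^2+C|I|\,\|f\|_\mu^2 .
$$
\end{lemma}

\begin{proof}
Apply Lemma~\ref{filter} to an interval of length $|I|/(4n)$, and pass to the
coordinate above. Then $\int\omega\le6ns$ and $|\omega'|\le\pi/(3n)$. As in
Step~1 of Lemma~\ref{outer}, the set $E=\{\omega>1/2\}$ is covered by $Cs$
intervals of length $n$. The power $\omega^n$ is the symbol of a function
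supported in $[-\frac16,\frac16]$. So on $I'$ we have $f=f_1+f_2+f_3$, where
$$
\widehat{f_1}=\one_E\,\omega^n\,\widehat{f\one_{2I}},\qquad
\widehat{f_2}=\one_{\bR\setminus E}\,\omega^n\,\widehat{f\one_{2I}},\qquad
f_3=\int(1-\omega^n)ae_\xi\,d\mu .
$$
Clearly $\|f_2\|_2\le2^{-n}\|f\|_{2I}$.

The Fourier coefficients of $Wf_1$ on $I'$ are
$\int_E\widehat W(m-\xi)\widehat{f_1}(\xi)\,d\xi$, $m\in\bZ$. There are at most
$Csn$ integers $m$ with $\dist(m,E)<4n$. By \eqref{eq:W} and Schur's test, the
other coefficients have $\ell^2$-norm at most $C2^{-n}\|f\|_{2I}$.

Since $(1-\omega^n)^2\le n(1-\omega)$, we have
$\|f_3\|_{A(\bR)}\le\sqrt{ns}\,\|f\|_\mu$. Also
$\sum_m|\widehat W(m-\xi)|\le Cn$ for every $\xi$. So the Fourier coefficients
of $Wf_3$ have $\ell^1$-norm at most $C\sqrt{sn^3}\,\|f\|_\mu$. After the
$\lceil sn^3\rceil$ largest are removed, the rest have $\ell^2$-norm at most
$C\|f\|_\mu$.

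Let $P$ consist of the terms singled out in the last two paragraphs, and return
to the original coordinate.
\end{proof}

We use the following theorem of Hassanieh, Indyk, Katabi, and Price
\cite{HIKP}. \emph{Let $L\ge K$ be a power of two and let $v\in\bC^L$. A
randomized algorithm, using $\cO(K\log L\log(L/\epsilon))$ operations and
entries of $v$, lists the nonzero Fourier coefficients of a vector $z$ such
that, with probability at least $2/3$,}
\begin{equation}\label{eq:hikp}
|v-z|\le2\min_{v'}|v-v'|+\epsilon|v| .
\end{equation}
\emph{Here $|\cdot|$ is the Euclidean norm, and $v'$ ranges over the vectors
with at most $K$ nonzero Fourier coefficients.}

The failure probability can be reduced in the usual way. Run the algorithm
$\cO(\log J)$ times, and select the output whose median distance to the others
is least. These distances are computed from the coefficient lists. Then
\eqref{eq:hikp} holds, with the right side tripled, except with probability
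$1/(40J)$.

\begin{proof}[Proof of Theorem~\ref{algo}]
Let $L$ be the least power of two above $2K+s(R+s^2)/\epsilon$. For each
$I\in\cI_J$, place $L$ equally spaced points in $I'$, with spacing $|I'|/L$ and
a uniformly random shift. Write $|v|_I^2=(|I'|/L)\sum|v(y)|^2$, the sum being
over this grid. Its expectation is $\|v\|_{I'}^2$.

Apply the sparse Fourier transform to the values of $W(f+g)$ on the grid, and
call the result $z_I$. For $x\in I$, let $f^\#(x)$ be the value of $z_I$ at the
nearest grid point in $I$. Put $f^\#=0$ outside $[2^{-J},1-2^{-J}]$. There are
fewer than $2J$ intervals, and a value of $W$ costs a number of operations
polynomial in $n$. So the number of samples and operations is as claimed.

Let $P$ be given by Lemma~\ref{sparse}. Its restriction to the grid is
admissible as $v'$ in \eqref{eq:hikp}. With probability at least $19/20$, we
therefore have for all $I$
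$$
|z_I-Wf|_I\le C\big(|Wf-P|_I+|g|_I+\epsilon|f|_I\big).
$$
By Lemma~\ref{sparse} and bounded overlap, the sum over $I$ of the squared
right sides has expectation at most $C\Delta^2$, where
$\Delta=\|g\|_Q+\|f\|_\mu+\epsilon\|f\|_Q$. By Markov's inequality, with
probability at least $9/10$,
$$
\sum_I|z_I-Wf|_I^2\le C\Delta^2 .
$$
Recall that $W=1$ on $I$. By Lemma~\ref{crude}, rounding to the grid changes
$f$ by at most $C\epsilon\cN(f)$, and the two omitted end intervals contribute
at most $C\epsilon^2\cN(f)^2$ to $\|f\|_Q^2$. Hence
$\|f^\#-f\|_Q\le C\Delta$. For $f\in\cE_k$, choose $\mu$ as in
Corollary~\ref{cor}(i), with $t$ so large that
$\|f\|_\mu\le\epsilon\|f\|_Q$.
\end{proof}

\end{document}
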